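\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{Payne's conjecture on membrane and buckling eigenvalues: odd indices in the plane and symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
Payne conjectured in 1955 that the $(k+1)$-th Dirichlet eigenvalue of a Euclidean domain never exceeds its $k$-th buckling eigenvalue. For general domains this was known only for $k=1$. We prove it for every odd $k$ on every planar open set of finite measure. In higher dimensions we prove it for every odd $k$ on centrally symmetric sets, and for every $k$ on circular subsets of $\mathbb C^n$ and on radial sets. The results extend to polyharmonic problems. The conjecture for even $k$ on general planar domains, and for general domains in dimension at least three, is not settled here.

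\vspace{11pt}
\noindent{\bf Keywords:} Payne's conjecture; buckling problem; Dirichlet Laplacian; variational principle; sum rules; polyharmonic operators.

\vspace{6pt}
\noindent{\bf 2020 Mathematics Subject Classification:} 35P15, 35J40, 58J50, 74K20.

\section{Introduction}

Let $\Omega\subset\mathbb R^d$, $d\geq2$, be an open set of finite measure. Let $\lambda_k$ and $\Lambda_k$ be the $k$-th eigenvalues of the fixed membrane and of the buckling of a clamped plate on $\Omega$. In 1955 Payne \cite{Pa} proved that $\lambda_2\leq\Lambda_1$, and conjectured that
\begin{equation}\label{payne}
\lambda_{k+1}\leq\Lambda_k
\end{equation}
for all $k\geq1$. His setting was the plane, and the question has since been asked in every dimension.

Without the shift of the index, the inequality $\lambda_k\leq\Lambda_k$ is a consequence of the min-max principle. Strict versions and related comparisons can be found in \cite{Ke,Liu}. We refer to \cite{Fr} for a discussion of \eqref{payne}, and to \cite{BLPS21} for the behaviour of $\Lambda_k$ as $k\to\infty$. The recent sharp comparison between $\Lambda_1$ and $\lambda_1$, see \cite{DSZ} and the references therein, concerns the first eigenvalues only. To the best of our knowledge, \eqref{payne} has not been established on general domains for any $k\geq2$.

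The conjecture is sensitive to the ambient space. Buoso, Luzzini, Provenzano and Stubbe \cite[\S6.3]{BLPS} observed that the buckling spectrum of the whole sphere is the Laplace spectrum with the zero eigenvalue removed, so that \eqref{payne} is an equality for all $k$. On the other hand, Buoso and Lotoreichik \cite{BL} have recently shown that \eqref{payne} fails on hemispheres and on some flat and hyperbolic cylinders.

Our first aim is to prove \eqref{payne} in the plane for all odd $k$, with no assumption on the regularity or the topology of $\Omega$ (Theorem \ref{odd}). The result is sharp: the disk gives equality for $k=1$ and for $k=3$. We also exhibit an eigenvalue problem, lying between the two given ones, all of whose eigenvalues have even multiplicity (Theorem \ref{double}).

Our second aim is to treat symmetric sets in any dimension. We show that if \eqref{payne} fails for some $k$, then every symmetry of $\Omega$ without fixed vectors has zero trace on the span of the first $k$ Dirichlet eigenfunctions (Theorem \ref{trace}). This gives \eqref{payne} for all odd $k$ when $\Omega=-\Omega$. It gives the full conjecture for circular sets in $\mathbb C^n$ and for radial sets (Corollaries \ref{free} and \ref{all}).

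These results fall short of the whole conjecture. We do not prove \eqref{payne} for even $k$ on general planar domains, nor for general domains with $d\geq3$. The first restriction is intrinsic to the planar proof, which also works on flat cylinders, where \eqref{payne} can fail for any even $k$ (Proposition \ref{cyl}).

As for the method, it rests on two ideas which have analogues in \cite{BLPS}. The first is to extend the buckling eigenfunctions $u_j$ by zero and to use their gradients as a trial family for the Laplacian. In \cite[\S6.3]{BLPS} this is done through the averaged variational principle of \cite{EHIS}. The second underlies the sum rules of \cite{HS} and \cite[\S7]{BLPS}: the block of a commutator formed by the first $k$ eigenfunctions is skew-symmetric, and therefore drops out of a trace. A sum over the whole trial family does not detect a shift by one index, so we keep this block instead of summing it. For the commutator $[-\Delta,x_1+ix_2]$ it is a complex skew-symmetric matrix, hence singular when $k$ is odd, and its kernel supplies the missing trial function.

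Derivatives of eigenfunctions were used as trial functions already by Payne \cite{Pa}, and later by Levine and Weinberger \cite{LW}. Enlarging a spectral subspace by one orthogonal function is the device of Filonov \cite{Fi}. The parity argument is an elementary analogue of the mod $2$ index of $\bar\partial$ in \cite{At}, and the trace argument is modelled on the fixed point formula of \cite{AB}.

Section \ref{pre} contains the notation and two lemmas. Planar sets are treated in Section \ref{plane} and symmetric sets in Section \ref{sym}. Section \ref{cylinder} is devoted to the flat cylinder, and Section \ref{higher} to operators of higher order.

\section{Preliminaries and notation}\label{pre}

The set $\Omega$ is always non-empty, open and of finite measure. Functions are complex valued. The elements of $H^m_0(\Omega)$ are extended by zero to $\mathbb R^d$, and each derivative $\partial_a$ maps $H^{m+1}_0(\Omega)$ into $H^m_0(\Omega)$. Denoting by $\hat u$ the unitary Fourier transform, we set
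\[
a_m(u,v)=\int_{\mathbb R^d}|\xi|^{2m}\,\hat u(\xi)\,\overline{\hat v(\xi)}\,d\xi,\qquad u,v\in H^m_0(\Omega).
\]
Thus $a_0$ is the $L^2$ product, $a_1(u,v)=\int\nabla u\cdot\nabla\bar v$ and $a_2(u,v)=\int\Delta u\,\Delta\bar v$. Sesquilinear forms are linear in the first argument, and we write $a[u]$ for $a(u,u)$. Since $|\Omega|<\infty$, the form $a_m$ is an equivalent scalar product on $H^m_0(\Omega)$, and the embedding of $H^{m+1}_0(\Omega)$ into $H^m_0(\Omega)$ is compact.

The membrane and buckling problems are
\[
\begin{cases}-\Delta\varphi=\lambda\varphi&\text{in }\Omega,\\ \varphi=0&\text{on }\partial\Omega,\end{cases}
\qquad\qquad
\begin{cases}\Delta^2u=-\Lambda\Delta u&\text{in }\Omega,\\ u=\partial_\nu u=0&\text{on }\partial\Omega,\end{cases}
\]
in the weak sense. Their eigenvalues, repeated according to multiplicity, are
\begin{equation}\label{minmax}
\lambda_k=\min_{\substack{E\subset H^1_0(\Omega)\\ \dim E=k}}\ \max_{u\in E\setminus\{0\}}\frac{a_1[u]}{a_0[u]},
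\qquad
\Lambda_k=\min_{\substack{E\subset H^2_0(\Omega)\\ \dim E=k}}\ \max_{u\in E\setminus\{0\}}\frac{a_2[u]}{a_1[u]}.
\end{equation}
We fix {\it real} eigenfunctions $\varphi_j$ and $u_j$, orthonormal with respect to $a_0$ and $a_1$ respectively. We denote by $P_k$ and $S_k$ the {\it complex} spans of $\varphi_1,\dots,\varphi_k$ and of $u_1,\dots,u_k$. For $z>0$ we put
\[
Q_z=a_1-za_0\ \text{ on }H^1_0(\Omega),\qquad B_z=a_2-za_1\ \text{ on }H^2_0(\Omega).
\]

\begin{lemma}\label{forms}
Let $z>0$ and $u,v\in H^2_0(\Omega)$. Then:
\begin{enumerate}
\item[i)] $Q_z(\partial_au,v)=-Q_z(u,\partial_av)$;
\item[ii)] $Q_z(\partial_au,\partial_bv)=Q_z(\partial_bu,\partial_av)$ and $\sum_{a=1}^dQ_z(\partial_au,\partial_av)=B_z(u,v)$;
\item[iii)] if $u\neq0$ and $B_z[u]\leq0$, then $Q_z[u]<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Fourier variables $Q_z$, $B_z$ and $\partial_a$ correspond to multiplication by $|\xi|^2-z$, $|\xi|^2(|\xi|^2-z)$ and $i\xi_a$. This gives i) and ii). Moreover, for $u\neq0$,
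\[
B_z[u]-zQ_z[u]=\int_{\mathbb R^d}(|\xi|^2-z)^2|\hat u(\xi)|^2\,d\xi>0,
\]
which gives iii).
\end{proof}

\begin{lemma}\label{extra}
Let $k\geq1$ and $z=\Lambda_k$. Then $B_z\leq0$ on $S_k$, the form $Q_z$ is negative definite on $S_k$, and $\lambda_k<\Lambda_k$. If there exists $v\in H^1_0(\Omega)\setminus\{0\}$ such that
\[
Q_z[v]\leq0\qquad\text{and}\qquad Q_z(v,u_j)=0\quad\text{for }j=1,\dots,k,
\]
then $\lambda_{k+1}\leq\Lambda_k$. This inequality is strict if $Q_z[v]<0$.
\end{lemma}

\begin{proof}
We have $B_z[\sum_jc_ju_j]=\sum_j(\Lambda_j-z)|c_j|^2\leq0$. By Lemma \ref{forms} iii), $Q_z$ is negative definite on $S_k$, and \eqref{minmax} yields $\lambda_k<z$.

A non-zero element of $S_k$ cannot be $Q_z$-orthogonal to $S_k$, so $v\notin S_k$. Hence $E=S_k\oplus\mathbb Cv$ has dimension $k+1$, and
\[
Q_z[u+tv]=Q_z[u]+|t|^2Q_z[v]\leq0\qquad\text{for all }u\in S_k,\ t\in\mathbb C.
\]
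If $Q_z[v]<0$, then $Q_z$ is negative definite on $E$. Both conclusions follow from \eqref{minmax}.
\end{proof}

\section{Planar domains}\label{plane}

In this section $d=2$. We write $\zeta=x_1+ix_2$, $\bar\partial=\frac12(\partial_1+i\partial_2)$ and $\partial=\frac12(\partial_1-i\partial_2)$. Note that $[-\Delta,\zeta]=-4\bar\partial$, and that
\begin{equation}\label{dbar}
4a_0[\bar\partial w]=a_1[w]\qquad\text{for all }w\in H^1_0(\Omega).
\end{equation}

\subsection{Odd indices}

\begin{thm}\label{odd}
Let $\Omega\subset\mathbb R^2$ be an open set of finite measure and let $k$ be odd. Then
\[
\lambda_{k+1}\leq\Lambda_k.
\]
If equality holds, there is a buckling eigenfunction $u$ with eigenvalue $\Lambda_k$ such that $\bar\partial u$ is a Dirichlet eigenfunction with the same eigenvalue.
\end{thm}

\begin{proof}
Let $z=\Lambda_k$ and consider the complex $k\times k$ matrix
\[
C_{ij}=Q_z(\bar\partial u_i,u_j)=\tfrac12Q_z(\partial_1u_i,u_j)+\tfrac{\sqrt{-1}}2\,Q_z(\partial_2u_i,u_j).
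\]
The form $Q_z$ is symmetric on real functions. Hence, by Lemma \ref{forms} i),
\[
Q_z(\partial_au_i,u_j)=-Q_z(u_i,\partial_au_j)=-Q_z(\partial_au_j,u_i).
\]
Therefore $C^T=-C$. Since $k$ is odd, $\det C=0$, and there exists $c\in\mathbb C^k\setminus\{0\}$ with $\sum_ic_iC_{ij}=0$ for all $j$. We set
\[
u=\sum_{i=1}^kc_iu_i\in S_k,\qquad v=\bar\partial u\in H^1_0(\Omega).
\]
By construction $Q_z(v,u_j)=0$ for $j=1,\dots,k$, and $v\neq0$ by \eqref{dbar}. By Lemma \ref{forms} ii) the mixed terms in $Q_z[v]$ cancel, and
\[
4Q_z[v]=Q_z[\partial_1u]+Q_z[\partial_2u]=B_z[u]\leq0.
\]
Lemma \ref{extra} now gives $\lambda_{k+1}\leq\Lambda_k$.

Assume that $\lambda_{k+1}=z$, and let $W$ be the $Q_z$-orthogonal complement of $S_k$, so that $H^1_0(\Omega)=S_k\oplus W$. By the last assertion of Lemma \ref{extra}, $Q_z\geq0$ on $W$. Since $v\in W$, we get $Q_z[v]=0$. The Cauchy--Schwarz inequality on $W$ shows that $Q_z(v,\cdot)$ vanishes on $W$, hence on all of $H^1_0(\Omega)$. Thus $v$ is a Dirichlet eigenfunction with eigenvalue $z$. Finally $B_z[u]=0$, so $c_i=0$ whenever $\Lambda_i<z$.
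\end{proof}

\begin{rem}
Let $j_{l,s}$ be the $s$-th positive zero of the Bessel function $J_l$. On the unit disk
\[
\lambda_2=\lambda_3=\Lambda_1=j_{1,1}^2,\qquad\lambda_4=\lambda_5=\Lambda_2=\Lambda_3=j_{2,1}^2,
\]
so equality holds for $k=1$ and $k=3$. On the union of $k$ disjoint unit disks $\lambda_{k+1}=\Lambda_k=j_{1,1}^2$. Hence Theorem \ref{odd} is sharp for every odd $k$.
\end{rem}

\begin{rem}
If \eqref{payne} fails on a planar set, then $k$ is even and
\[
\lambda_k\leq\Lambda_{k-1}\leq\Lambda_k<\lambda_{k+1}<\Lambda_{k+1}.
\]
In particular it cannot fail for two consecutive indices, nor when $\Lambda_k=\Lambda_{k+1}$.
\end{rem}

\subsection{An intermediate problem with double eigenvalues}

The parity in Theorem \ref{odd} can be attached to a single operator. Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto the closed subspace $\mathcal A$ of holomorphic functions. Define $K$ on $H^1_0(\Omega)$ by
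\[
a_1(Ku,v)=a_0\big((1-\Pi)u,v\big)\qquad\text{for all }v\in H^1_0(\Omega).
\]
The operator $K$ is compact, self-adjoint and non-negative with respect to $a_1$. It is injective, because $\mathcal A\cap H^1_0(\Omega)=\{0\}$ by \eqref{dbar}. The reciprocals of its eigenvalues are
\[
\sigma_k=\min_{\substack{E\subset H^1_0(\Omega)\\ \dim E=k}}\ \max_{u\in E\setminus\{0\}}\frac{a_1[u]}{a_0[(1-\Pi)u]}.
\]
This construction is analogous to the description of the buckling problem through the Krein extension \cite{AGMST}, with holomorphic functions in place of harmonic ones.

\begin{thm}\label{double}
Let $\Omega\subset\mathbb R^2$ be an open set of finite measure. For all $j\geq1$,
\[
\lambda_{2j}\leq\sigma_{2j}=\sigma_{2j-1}\leq\Lambda_{2j-1}.
\]
\end{thm}

\begin{proof}
Since $a_0[(1-\Pi)u]\leq a_0[u]$, we have $\lambda_k\leq\sigma_k$ for all $k$.

By Weyl's lemma, $g\in L^2(\Omega)$ is holomorphic if and only if $\int_\Omega g\,\bar\partial w=0$ for all $w\in H^1_0(\Omega)$. Hence $\mathcal A^\perp$ is the closure of $\{\overline{\bar\partial w}:w\in H^1_0(\Omega)\}$, and
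\begin{equation}\label{dist}
a_0[(1-\Pi)u]=\sup_{w\in H^1_0(\Omega)\setminus\{0\}}\frac{\left|\int_\Omega u\,\bar\partial w\right|^2}{a_0[\bar\partial w]}.
\end{equation}
For $u\in H^2_0(\Omega)\setminus\{0\}$ we may take $w=\partial\bar u$, for which $4\bar\partial w=\Delta\bar u$. We obtain $a_0[(1-\Pi)u]\geq a_1[u]^2/a_2[u]$. By \eqref{minmax}, $\sigma_k\leq\Lambda_k$ for all $k$.

It remains to show that each eigenspace of $K$ has even dimension. Define a bounded antilinear operator $J$ on $H^1_0(\Omega)$ by
\[
a_1(w,Ju)=2\int_\Omega w\,\bar\partial u\qquad\text{for all }w\in H^1_0(\Omega).
\]
Integration by parts gives $a_1(w,Ju)=-a_1(u,Jw)$. By \eqref{dbar} and \eqref{dist},
\[
a_1[Ju]=\sup_{w\neq0}\frac{|a_1(w,Ju)|^2}{a_1[w]}=a_0[(1-\Pi)u]=a_1(Ku,u).
\]
On the other hand $a_1[Ju]=-a_1(u,J^2u)$. This number is real, so it also equals $-a_1(J^2u,u)$. The complex linear operators $K$ and $-J^2$ thus have the same quadratic form, and $K=-J^2$.

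It follows that $J$ commutes with $K$. Since the eigenvalues of $K$ are real, $J$ preserves each eigenspace. On an eigenspace, $(w,u)\mapsto a_1(w,Ju)$ is a complex bilinear skew-symmetric form. It is non-degenerate, because $a_1[Ju]>0$ for $u\neq0$. The dimension of the eigenspace is therefore even.
\end{proof}

\section{Symmetric domains in $\mathbb R^d$}\label{sym}

In higher dimensions we replace $\bar\partial$ by the Hodge--Dirac operator. Its matrix has no reason to be singular in general, but a symmetry of $\Omega$ can force it to be.

\subsection{A trace condition}

If $g\in O(d)$ and $g\Omega=\Omega$, then $g$ acts on functions by $u\mapsto u\circ g^{-1}$, and this action preserves the forms $a_m$. When $\lambda_k<\lambda_{k+1}$ the space $P_k$ is invariant, and the trace of $g$ on it is
\[
\chi_k(g)=\sum_{j=1}^k\int_\Omega\varphi_j(g^{-1}x)\,\varphi_j(x)\,dx.
\]

\begin{thm}\label{trace}
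Let $\Omega\subset\mathbb R^d$ be an open set of finite measure, and suppose that $\lambda_{k+1}>\Lambda_k$. Then $\lambda_k<\lambda_{k+1}$, and
\[
\chi_k(g)\det(I-g)=0
\]
for every $g\in O(d)$ with $g\Omega=\Omega$.
\end{thm}

\begin{proof}
Let $z=\Lambda_k$. By Lemma \ref{extra}, applied with the indices $k$ and $k+1$,
\[
\lambda_k<\Lambda_k<\lambda_{k+1}<\Lambda_{k+1}.
\]
Hence both $P_k$ and $S_k$ are invariant under $g$. Let $\pi$ be the $a_0$-orthogonal projection onto $P_k$. It commutes with $g$, and
\begin{equation}\label{pos}
Q_z[w]\geq(\lambda_{k+1}-z)\,a_0[w]\qquad\text{if }w\in H^1_0(\Omega)\text{ and }\pi w=0.
\end{equation}
Since $Q_z$ is negative definite on $S_k$, the map $\pi:S_k\to P_k$ is injective, hence bijective. So the trace of $g$ on $S_k$ is also $\chi_k(g)$.

Let $V^+$ and $V^-$ be the even and odd parts of the complexified exterior algebra of $\mathbb R^d$. Both have dimension $2^{d-1}$. For $\xi\in\mathbb R^d$ let
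\[
c(\xi)\omega=\xi\wedge\omega-\iota_\xi\omega,
\]
where $\iota_\xi$ is the contraction with $\xi$. Then $c(\xi)$ maps $V^+$ into $V^-$, and
\[
|c(\xi)\omega|=|\xi|\,|\omega|,\qquad g\,c(\xi)\,g^{-1}=c(g\xi).
\]
We extend $\pi$ and all the forms componentwise to functions with values in $V^\pm$, and we set
\[
D\psi=\sum_{a=1}^dc(e_a)\,\partial_a\psi.
\]
The operator $D$ commutes with the action $\psi\mapsto g\,\psi(g^{-1}\,\cdot)$. Since $\widehat{D\psi}(\xi)=ic(\xi)\hat\psi(\xi)$, for $\psi\in S_k\otimes V^+$ we have
\[
a_0[D\psi]=a_1[\psi],\qquad Q_z[D\psi]=B_z[\psi]\leq0.
\]
If $\pi D\psi=0$, then \eqref{pos} forces $D\psi=0$, and so $\psi=0$. Therefore
\[
\pi D:S_k\otimes V^+\longrightarrow P_k\otimes V^-
\]
is injective. The two spaces have the same dimension, so $\pi D$ is an isomorphism, and it intertwines the two actions of $g$. Taking traces,
\[
\chi_k(g)\operatorname{tr}(g|V^+)=\chi_k(g)\operatorname{tr}(g|V^-).
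\]
We conclude by the identity $\operatorname{tr}(g|V^+)-\operatorname{tr}(g|V^-)=\det(I-g)$.
\end{proof}

\subsection{Consequences}

A subgroup of $O(d)$ acts freely on $\mathbb S^{d-1}$ precisely when $\det(I-g)\neq0$ for all its elements $g\neq I$.

\begin{cor}\label{free}
Let $\Omega\subset\mathbb R^d$ be an open set of finite measure, invariant under a finite group $\Gamma\subset O(d)$ which acts freely on $\mathbb S^{d-1}$. Then \eqref{payne} holds for every $k$ which is not a multiple of $|\Gamma|$. In particular:
\begin{enumerate}
\item[i)] if $\Omega=-\Omega$, then \eqref{payne} holds for every odd $k$;
\item[ii)] if $d=2$ and $\Omega$ is invariant under a rotation of order $m$, then \eqref{payne} holds for every $k$ which is not a multiple of $\operatorname{lcm}(2,m)$.
\end{enumerate}
\end{cor}

\begin{proof}
If \eqref{payne} fails, then $\chi_k(g)=0$ for all $g\in\Gamma\setminus\{I\}$ by Theorem \ref{trace}. The subspace of $\Gamma$-invariant elements of $P_k$ then has dimension
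\[
\frac1{|\Gamma|}\sum_{g\in\Gamma}\chi_k(g)=\frac k{|\Gamma|},
\]
so $|\Gamma|$ divides $k$. For i) take $\Gamma=\{\pm I\}$. For ii) take the cyclic group of order $m$ and use Theorem \ref{odd} as well.
\end{proof}

For continuous groups no exceptional index is left.

\begin{cor}\label{all}
Let $\Omega$ be an open set of finite measure. Inequality \eqref{payne} holds for all $k\geq1$ in each of the following cases:
\begin{enumerate}
\item[i)] $\Omega\subset\mathbb C^n=\mathbb R^{2n}$ is circular, that is, $e^{i\theta}\Omega=\Omega$ for all $\theta\in\mathbb R$;
\item[ii)] $\Omega\subset\mathbb R^d$ is invariant under $O(d)$.
\end{enumerate}
\end{cor}

\begin{proof}
For i), apply Corollary \ref{free} to the group of $(k+1)$-th roots of unity. This also proves ii) when $d$ is even.

Let $d\geq3$ be odd, and suppose that \eqref{payne} fails. Let $g_\theta$ act as multiplication by $e^{i\theta}$ on $\mathbb R^{d-1}=\mathbb C^{(d-1)/2}$ and change the sign of $x_d$. For $0<\theta<2\pi$ we have $\det(I-g_\theta)\neq0$, so $\chi_k(g_\theta)=0$. By continuity $\chi_k(g_0)=0$, where $g_0$ is the reflection in the hyperplane $\{x_d=0\}$.

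As a representation of $O(d)$, the space $P_k$ is a non-empty direct sum of copies of the spaces $\mathcal H_l$ of homogeneous harmonic polynomials of degree $l$. An element of $\mathcal H_l$ is determined by its restriction to $\{x_d=0\}$ and by its normal derivative there. These are arbitrary homogeneous polynomials in $d-1$ variables, of degrees $l$ and $l-1$, and they determine its even and odd parts respectively. The trace of $g_0$ on $\mathcal H_l$ is therefore
\[
\binom{l+d-2}{d-2}-\binom{l+d-3}{d-2}=\binom{l+d-3}{d-3}>0.
\]
Hence $\chi_k(g_0)>0$, a contradiction.
\end{proof}

\begin{rem}
Case i) contains all products of disks and annuli, all Reinhardt domains of finite measure, and the unit ball of any complex norm on $\mathbb C^n$. Case ii) contains the spherical shells in every dimension.
\end{rem}

\section{The flat cylinder}\label{cylinder}

We now show that the argument of Theorem \ref{odd} cannot reach even indices. Let $\mathcal C_\varepsilon=(0,1)\times(\mathbb R/\varepsilon\mathbb Z)$ with the flat metric. The failure of \eqref{payne} on flat cylinders is due to Buoso and Lotoreichik \cite{BL}. The next statement identifies the indices for which it can occur.

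\begin{prop}\label{cyl}
If $k$ is odd, then $\lambda_{k+1}\leq\Lambda_k$ on $\mathcal C_\varepsilon$ for all $\varepsilon>0$. If $k$ is even and $\varepsilon<\frac2{k+1}$, then $\lambda_{k+1}>\Lambda_k$ on $\mathcal C_\varepsilon$.
\end{prop}

\begin{proof}
We use the Fourier transform in $x_1$ and Fourier series in $x_2$. For each frequency $\xi_2$, the symbol $|\xi|^2-z$ vanishes for at most two values of $\xi_1$. Hence Lemmas \ref{forms} and \ref{extra} and identity \eqref{dbar} remain valid, and the proof of Theorem \ref{odd} applies without change.

Both eigenvalue problems split into a problem for functions independent of $x_2$ and a problem for functions with zero mean in $x_2$. For the latter functions, both quotients in \eqref{minmax} are at least $(2\pi/\varepsilon)^2$, which exceeds $(k+1)^2\pi^2$ when $\varepsilon<\frac2{k+1}$. Up to the value $(k+1)^2\pi^2$ the two spectra are then those of the interval $(0,1)$, namely
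\[
\lambda_j=j^2\pi^2,\qquad\Lambda_{2j-1}=(2j\pi)^2,\qquad\Lambda_{2j}=4t_j^2,
\]
where $t_j$ is the solution of $\tan t=t$ in $(j\pi,j\pi+\frac\pi2)$. For $k=2j$ we get $\Lambda_k<(2j+1)^2\pi^2=\lambda_{k+1}$.
\end{proof}

\begin{rem}
A proof of \eqref{payne} for even $k$ must therefore use a feature of the plane which the cylinder lacks, such as two global coordinate functions or the rotations. Corollary \ref{free} ii) is an instance of the second possibility.
\end{rem}

\section{Higher order operators}\label{higher}

Let $p>q\geq0$ be integers. We consider the problem $(-\Delta)^pu=\Lambda(-\Delta)^qu$ in $H^p_0(\Omega)$, with eigenvalues
\[
\Lambda^{p,q}_k=\min_{\substack{E\subset H^p_0(\Omega)\\ \dim E=k}}\ \max_{u\in E\setminus\{0\}}\frac{a_p[u]}{a_q[u]}.
\]
Thus $\Lambda_k^{1,0}=\lambda_k$ and $\Lambda_k^{2,1}=\Lambda_k$, while $\Lambda_k^{2,0}$ are the eigenvalues of the vibrating clamped plate.

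\begin{thm}
Let $\Omega\subset\mathbb R^d$ be an open set of finite measure. The inequality
\[
\Lambda^{p,q}_{k+1}\leq\Lambda^{p+1,q+1}_k
\]
holds for every odd $k$ if $d=2$. In any dimension, it holds for the sets and the indices described in Corollaries \ref{free} and \ref{all}.
\end{thm}

\begin{proof}
We now let $Q_z=a_p-za_q$ on $H^p_0(\Omega)$ and $B_z=a_{p+1}-za_{q+1}$ on $H^{p+1}_0(\Omega)$. We let $P_k$ and $S_k$ be spanned by the first $k$ real eigenfunctions of the two problems. The symbol of $B_z$ is $|\xi|^2$ times that of $Q_z$, so statements i) and ii) of Lemma \ref{forms} hold on $H^{p+1}_0(\Omega)$. With $t=z^{1/(p-q)}$ and $u\neq0$,
\[
B_z[u]-tQ_z[u]=\int_{\mathbb R^d}|\xi|^{2q}\left(|\xi|^{2(p-q)}-t^{p-q}\right)\left(|\xi|^2-t\right)|\hat u(\xi)|^2\,d\xi>0,
\]
so iii) holds too. Lemma \ref{extra} and Theorem \ref{odd} follow from these three properties and the min-max principle, exactly as before.

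In the proof of Theorem \ref{trace} we take for $\pi$ the $a_q$-orthogonal projection onto $P_k$, and for $\chi_k$ the character of $P_k$. Inequality \eqref{pos} becomes
\[
Q_z[w]\geq\left(\Lambda^{p,q}_{k+1}-z\right)a_q[w]\qquad\text{if }w\in H^p_0(\Omega)\text{ and }\pi w=0.
\]
The rest of that proof, and the proofs of Corollaries \ref{free} and \ref{all}, are unchanged.
\end{proof}

\end{document}
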